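\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=25mm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}

\newcommand{\ind}{\mathrel{\ooalign{\hfil$\mid$\hfil\cr\raisebox{-0.6ex}{$\smile$}\cr}}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\U}{\operatorname{U}}

\title{Countably categorical stable structures of finite dp-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every $\omega$-categorical stable structure of finite dp-rank is $\omega$-stable. This answers a question of Simon. More generally, an $\omega$-categorical theory of finite burden has finite SU-rank if it is simple, and finite thorn-rank if it is rosy. The main tool is a study of minimally dependent families of tuples. It allows us to divide each orbit into definable pieces such that the set of pieces has finite rank.
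\end{abstract}

\section{Introduction}

A countable structure is $\omega$-categorical if its automorphism group has finitely many orbits on $n$-tuples for every $n$. The standard examples are the ultrahomogeneous structures in finite relational languages. The known structure theories for $\omega$-categorical structures rest on a finite notion of dimension. For instance, Cherlin, Harrington and Lachlan \cite{CHL} showed that the $\omega$-stable ones have finite Morley rank and are built from pure sets and from geometries over finite fields. It is therefore important to know when such a dimension exists.

\medskip
Lachlan \cite{Lac} proved that superstable $\omega$-categorical theories are $\omega$-stable, and he conjectured that stability suffices. Hrushovski \cite{HruP} refuted this conjecture. His counterexample has infinite dp-rank. Simon \cite[Question 8.2]{Sim} asked whether every $\omega$-categorical stable structure of finite dp-rank is $\omega$-stable. This question is the first obstacle to extending his classification programme for NIP structures beyond finite relational languages.

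\medskip
Earlier positive results restrict the language, the geometry of forking or the type of structure. For ultrahomogeneous structures in a finite relational language, finiteness of the rank was proved by Koponen \cite{Kop} in the binary simple case, by Baldwin, Freitag and Mutchnik \cite{BFM} in the simple case, and by Onshuus and Simon \cite{OS} in the rosy NIP case. Evans and Wagner \cite{EW} obtained finite rank for supersimple $\omega$-categorical theories that are CM-trivial. Dobrowolski and Wagner \cite{DW} analyzed $\omega$-categorical groups and rings of finite burden, and Palac\'in \cite{Pal} showed that simple theories of bounded finite weight are low.

\medskip
In this paper, we answer Simon's question affirmatively. The argument also applies to simple and to rosy theories. We state the result in terms of burden, which is bounded by the dp-rank and agrees with it in NIP theories.

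\begin{theoremintro}\label{thm:A}
Let $T$ be an $\omega$-categorical theory of finite burden.
\begin{enumerate}[(i)]
\item If $T$ is stable, then $T$ is $\omega$-stable.
\item If $T$ is simple, then $T$ is supersimple of finite SU-rank.
\item If $T$ is rosy, then $T$ is superrosy of finite thorn-rank.
\end{enumerate}
\end{theoremintro}

Ultrahomogeneous NIP structures in finite relational languages have finite dp-rank, so (iii) contains the finiteness theorem of \cite{OS}. All three parts follow from a quantitative statement about an abstract independence relation. Here, $\U$ is the associated rank, and $\beta(a)$ is the largest size of an independent family, over any base, on each member of which $a$ depends (see Section~\ref{sec:prelim}).

\begin{theoremintro}\label{thm:B}
Let $T$ be an $\omega$-categorical theory with a strict independence relation of bounded weight. Let $a$ be a real tuple, let $P$ be the set of realizations of $\tp(a)$, and let $t$ be the number of types of pairs from $P$. Then
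\[
\beta(a)\leq \U(a/\emptyset)\leq (t-1)\,\beta(a).
\]
If the automorphism group acts primitively on $P$, then $\U(a/\emptyset)=\beta(a)$.
\end{theoremintro}

Our strategy resembles that of Brenner and Heinrich \cite{BH}, who classified the ultrahomogeneous $2$-colored graphs whose color classes are disjoint unions of cliques. They study minimally omitted subgraphs by amalgamation. Since paths on three vertices are omitted, a common neighbor forces an edge, and this leaves essentially two options for a color class of such a subgraph: a clique of twins or an independent set. We consider the dependence graph on tuples of weight one, which is also a disjoint union of cliques. Minimally dependent families are analogous to minimally omitted subgraphs, and amalgamating them shows that the sequences relevant to us either contain twins or are independent. No result of \cite{BH} is formally needed.

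We draw on ideas from geometric stability theory. The construction of tuples of weight one in Lemma~\ref{lem:exist} is the classical one (see Hyttinen \cite{Hyt} and Pillay \cite{Pil}, and Onshuus and Usvyatsov \cite{OU} for rosy theories). Composing short dependencies into long ones appears in work of Goode \cite{Goo}. Our pieces resemble the first level of a type in the sense of Palac\'in and Wagner \cite{PW}. The new steps are Theorems~\ref{thm:twin} and~\ref{thm:piece}.

\medskip
Section~\ref{sec:prelim} fixes the terminology. Minimally dependent families are studied in Section~\ref{sec:circuits}, and Section~\ref{sec:bases} draws the consequences for domination. In Section~\ref{sec:pieces}, we introduce pieces and prove Theorem~\ref{thm:B}. Theorem~\ref{thm:A} is deduced in Section~\ref{sec:forking}. Section~\ref{sec:conclusion} discusses the hypotheses and some open problems.

\section{Preliminaries}\label{sec:prelim}

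Throughout, $T$ is a complete one-sorted theory in a countable language with infinite models. We work in a monster model with imaginaries, so $\acl$ and $\dcl$ include imaginary elements. Tuples are finite and sets are small. We write $XY$ for $X\cup Y$, and $X\equiv_D X'$ if $X$ and $X'$, suitably enumerated, have the same type over $D$. In this case, $X'$ is a \emph{conjugate} of $X$ over $D$. If $T$ is $\omega$-categorical and $A$ is finite, then every $A$-invariant relation on real tuples is definable over $A$.

\subparagraph{Independence relations.}
Following Adler \cite{Adl}, a \emph{strict independence relation} is a ternary relation $\ind$ on sets with the following properties.
\begin{enumerate}[({I}1)]
\item It is invariant under automorphisms, and $X\ind_D Y$ implies $Y\ind_D X$.
\item (Transitivity) $X\ind_D YZ$ holds if and only if $X\ind_D Y$ and $X\ind_{DY}Z$.
\item (Finite character) If $X_0\ind_D Y$ for all finite $X_0\subseteq X$, then $X\ind_D Y$.
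\item (Extension) For all $X,Y,D$, there is $X'\equiv_D X$ with $X'\ind_D Y$.
\item (Local character) For every tuple $a$, there is a cardinal $\kappa$ such that every set $Y$ has a subset $D$ of size less than $\kappa$ with $a\ind_D Y$.
\item (Strictness) If $a\ind_D a$, then $a\in\acl(D)$.
\end{enumerate}
These imply that $X\ind_D Y$ is equivalent to $\acl(DX)\ind_D\acl(DY)$. Forking in a simple theory and thorn-forking in a rosy theory are examples \cite{KP,Adl}. From now on, we fix such a relation. We use (I1) and (I2) without further mention.

If $X\ind_D Y$ fails, we say that $X$ \emph{depends on} $Y$ over $D$. A family $(X_i)$ of sets is \emph{independent} over $D$ if each member is independent from the union of the others. It suffices that each member is independent from the union of the preceding ones. We say that $Y$ \emph{dominates} $Z$ over $D$ if $X\ind_D Y$ implies $X\ind_D Z$ for every set $X$.

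\subparagraph{Rank and weight.}
The \emph{rank} $\U(a/A)$ is the supremum of all $m\in\mathbb N$ for which there are sets $A\subseteq Y_0\subseteq\dots\subseteq Y_m$ such that $a$ depends on $Y_{j+1}$ over $Y_j$ for all $j<m$. When it is finite, this is the SU-rank in the case of forking, and the thorn-U-rank in the case of thorn-forking. The latter is what we mean by thorn-rank.

Let $\beta(a)$ be the supremum of all $m\in\mathbb N$ for which there are a set $D$ and a family $(X_1,\dots,X_m)$, independent over $D$, such that $a$ depends on each $X_i$ over $D$. This number is determined by $\tp(a)$. The \emph{weight} $\wt(a/A)$ is defined in the same way, but only using sets $D\supseteq A$ with $a\ind_A D$. Thus $\wt(a/A)\leq\beta(a)$. We say that $\ind$ has \emph{bounded weight} if $\beta(a)$ is finite for every real tuple $a$. The same then holds for imaginary tuples, since they are definable over real ones.

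\begin{lemma}\label{lem:lower}
Every tuple $a$ satisfies $\beta(a)\leq\U(a/\emptyset)$.
\end{lemma}

\begin{proof}
Let $D,X_1,\dots,X_m$ be as in the definition of $\beta(a)$, and set $Y_j=DX_1\cdots X_j$. We have $X_{j+1}\ind_D Y_j$. So $a\ind_{Y_j}Y_{j+1}$ would imply $X_{j+1}\ind_D a$, which is false.
\end{proof}

A tuple $b\notin\acl(D)$ has \emph{weight one} over $D$ if the following holds for every $D'\supseteq D$ with $b\ind_D D'$: whenever $b$ depends on both $X$ and $Y$ over $D'$, the set $X$ depends on $Y$ over $D'$. In this situation, $b$ also has weight one over every such $D'$.

\section{Twins and minimally dependent families}\label{sec:circuits}

In this section and the next two, we assume that $\ind$ has bounded weight. We do not need $\omega$-categoricity before Section~\ref{sec:pieces}. Two tuples are \emph{twins} over $D$ if both have weight one over $D$ and they depend on each other over $D$. Our goal is to show that every dependence of a tuple of weight one can be witnessed by a twin.

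\begin{theorem}\label{thm:twin}
Suppose that $b$ has weight one over $D$ and depends on $Y$ over $D$. Then $b$ has a twin $b'$ over $D$ with $b'\ind_{DY}b$.
\end{theorem}

The first lemma justifies the terminology. It shows in particular that the dependence graph on the tuples of weight one is a disjoint union of cliques.

\begin{lemma}\label{lem:twins}
Twins over $D$ depend on the same sets over $D$. Hence replacing a member of an independent family over $D$ by a twin yields an independent family.
\end{lemma}

\begin{proof}
Let $b$ and $b'$ be twins. If $b$ depends on $X$, then $b$ depends on both $X$ and $b'$, so $b'$ depends on $X$. For the second claim, apply this to the union $X$ of the other members.
\end{proof}

A \emph{circuit} over $D$ is a finite family of sets that is not independent over $D$, while all its proper subfamilies are. Each member of a circuit depends on the union of the others. Circuits can be amalgamated along a member of weight one.

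\begin{lemma}\label{lem:glue}
Let $y$ have weight one over $D$, and let $(X_1,\dots,X_k,y)$ and $(y,Y_1,\dots,Y_l)$ be circuits over $D$. If $X_1\cdots X_k\ind_{Dy}Y_1\cdots Y_l$, then $(X_1,\dots,X_k,Y_1,\dots,Y_l)$ is a circuit over $D$.
\end{lemma}

\begin{proof}
The tuple $y$ depends on $X_1\cdots X_k$ and on $Y_1\cdots Y_l$. Hence these two sets depend on each other, and the new family is not independent.

By symmetry, it remains to show that it becomes independent when $Y_l$ is deleted. Set $Z=Y_1\cdots Y_{l-1}$. From $Z\ind_D y$ and $Z\ind_{Dy}X_1\cdots X_k$, we obtain $Z\ind_D X_1\cdots X_k$. As $(X_1,\dots,X_k)$ and $(Y_1,\dots,Y_{l-1})$ are independent families, so is their concatenation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twin}]
We may assume that $Y$ is finite. Indeed, $b$ depends on a finite subset $Y_0\subseteq Y$, and a twin $b'$ with $b'\ind_{DY_0}b$ has a conjugate over $DY_0b$ that is independent from $bY$ over $DY_0$. Suppose that the theorem fails. Then
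\begin{equation}\label{eq:star}
b'\equiv_{DY}b\ \text{ and }\ b'\ind_{DY}b\quad\text{imply}\quad b'\ind_D b.\tag{$*$}
\end{equation}

We first construct long circuits. Take an infinite family of conjugates of $b$ over $DY$ that is independent over $DY$. By \eqref{eq:star}, its members are pairwise independent over $D$. Each of them depends on $Y$ over $D$, and $\beta(Y)$ is finite. So the family is not independent over $D$, and it contains a circuit over $D$ with $k\geq3$ members. By extension and Lemma~\ref{lem:glue}, we can amalgamate this circuit with a copy of itself along one member. The result is a circuit with $2k-2>k$ members. Repeating this, we find a circuit
\[
(x,y_1,\dots,y_m)
\]
over $D$ that consists of conjugates of $b$ over $D$ and satisfies $m>\beta(b)$.

\medskip
Next, we attach a copy of $Y$ to every $y_i$. That is, we successively choose $Y_1,\dots,Y_m$ with
\[
y_iY_i\equiv_D bY\quad\text{and}\quad Y_i\ind_{Dy_i}x\,y_1\cdots y_m\,Y_1\cdots Y_{i-1}.
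\]
Starting from the independent family $(y_1,\dots,y_m)$, we may enlarge $y_i$ to $y_iY_i$ for $i=1,\dots,m$ in turn without losing independence. Hence
\begin{equation}\label{eq:pairs}
(y_1Y_1,\dots,y_mY_m)\text{ is independent over }D.
\end{equation}
In particular, $(y_1,\dots,y_m)$ is independent over $S=DY_1\cdots Y_m$. We claim that $x$ depends on every $y_i$ over $S$. This gives $m\leq\beta(x)=\beta(b)$, which is the desired contradiction.

\medskip
Fix $i$ and let $R$ be the union of the sets $Y_j$ with $j\neq i$. Each pair $(y_j,Y_j)$ is a circuit over $D$. Applying Lemma~\ref{lem:glue} for the indices $j\neq i$ in increasing order, we can replace $y_j$ by $Y_j$ in the circuit $(x,y_1,\dots,y_m)$. So $x$, $y_i$ and the sets $Y_j$ with $j\neq i$ form a circuit over $D$. It follows that
\begin{equation}\label{eq:x}
x\ind_D R,\quad\text{and $x$ depends on $y_i$ over $DR$.}
\end{equation}

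Suppose that $x\ind_S y_i$. By \eqref{eq:pairs}, we have $y_i\ind_{DY_i}R$, and hence $y_i\ind_{DY_i}Rx$. Choose $y'\equiv_{Sx}y_i$ with $y'\ind_{Sx}y_i$. Then $y'\ind_{DY_i}Rx$ holds as well, and therefore
\[
y'\ind_{DY_i}R\,x\,y_i.
\]
This has two consequences. First, \eqref{eq:star} applies to $y_i$ and $Y_i$, and it yields $y'\ind_D y_i$. Second, $R\ind_{DY_iy_i}y'$, which together with \eqref{eq:pairs} gives $R\ind_D y_iy'$. Combining the two, we obtain $y'\ind_{DR}y_i$. On the other hand, \eqref{eq:x} shows that $x$ has weight one over $DR$ and depends on both $y_i$ and its conjugate $y'$ over $DR$. This is impossible, and the claim follows.
\end{proof}

\section{Domination and bases}\label{sec:bases}

In this section, we describe an arbitrary tuple, up to domination, by tuples of weight one. We begin by applying Theorem~\ref{thm:twin} to several tuples at once.

\begin{lemma}\label{lem:dom}
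Let $\bar b=(b_1,\dots,b_n)$ be an independent family of tuples of weight one over $D$, each of which depends on $Y$ over $D$.
\begin{enumerate}[(i)]
\item For every set $X$, there is a family $\bar b'$ with $\bar b'\ind_{DY}X$ such that $b_i'$ is a twin of $b_i$ over $D$ for all $i$.
\item The set $Y$ dominates $\bar b$ over $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:twin}, each $b_i$ has a twin $b_i'$ with $b_i'\ind_{DY}b_i$. Passing to conjugates over $DYb_i$ for $i=1,\dots,n$ in turn, we achieve $b_i'\ind_{DY}Xb_1'\cdots b_{i-1}'$. This proves (i).

For (ii), let $X\ind_D Y$ and choose $\bar b'$ as in (i). Then $X\ind_D\bar b'$. By Lemma~\ref{lem:twins}, the family $\bar b'$ is independent over $D$, and hence so is $(X,b_1',\dots,b_n')$. Using Lemma~\ref{lem:twins} again, we find that $(X,b_1,\dots,b_n)$ is independent over $D$.
\end{proof}

Let $a\notin\acl(A)$ and $n=\wt(a/A)$. By strictness, we have $n\geq1$. A \emph{basis} for $a$ over $A$ is a pair $(M,\bar b)$ with the following properties: $M\supseteq A$ is a set with $a\ind_A M$, and $\bar b=(b_1,\dots,b_n)$ is an independent family of tuples of weight one over $M$, each of which depends on $a$ over $M$.

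\begin{lemma}\label{lem:exist}
Let $a\notin\acl(A)$. For every set $Y$, there is a basis $(M,\bar b)$ for $a$ over $A$ with $M\ind_A aY$.
\end{lemma}

\begin{proof}
By extension over $Aa$, it suffices to find some basis. Let $n=\wt(a/A)$. By finite character, there are $D_0\supseteq A$ with $a\ind_A D_0$ and tuples $b_1,\dots,b_n$, independent over $D_0$, each of which depends on $a$ over $D_0$. We enlarge $D_0$ so that $b_1$ obtains weight one.

Call a set $D\supseteq D_0$ \emph{admissible} if
\[
a\ind_{D_0}D\quad\text{and}\quad b_2\cdots b_n\ind_{D_0}Db_1.
\]
Over an admissible set, $\bar b$ is still independent and every $b_i$ still depends on $a$. Unions of chains of admissible sets are admissible by finite character. Hence local character provides an admissible set $D$ such that $b_1\ind_D D'$ holds for all admissible $D'\supseteq D$.

Suppose that $b_1$ does not have weight one over $D$. Then there are $D'\supseteq D$ with $b_1\ind_D D'$ and sets $X,X'$ with $X\ind_{D'}X'$, both depending on $b_1$ over $D'$. By extension, we may assume $D'XX'\ind_{Db_1}a\bar b$. This implies
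\[
D'\ind_D a\bar b\quad\text{and}\quad b_2\cdots b_n\ind_{D_0}D'XX'b_1.
\]
So $D'$ is admissible, and $(X,X',b_2,\dots,b_n)$ is independent over $D'$. As $\wt(a/A)=n$, the tuple $a$ is independent over $D'$ from one of $X$ and $X'$, say from $X$. Then $D'X$ is admissible. But $b_1$ depends on $D'X$ over $D$, contrary to the choice of $D$.

Now replace $D_0$ by $D$, and treat $b_2,\dots,b_n$ in the same way, one after the other. While $b_i$ is treated, each $b_j$ with $j\neq i$ is independent from the new base over the old one. So the tuples that already have weight one keep this property.
\end{proof}

\begin{lemma}\label{lem:basis}
If $(M,\bar b)$ is a basis for $a$ over $A$, then $a$ and $\bar b$ dominate each other over $M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dom}, the tuple $a$ dominates $\bar b$. Conversely, if $X\ind_M\bar b$ and $X$ depends on $a$ over $M$, then the family $(X,b_1,\dots,b_n)$ shows that $\wt(a/A)>n$.
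\end{proof}

\section{Pieces}\label{sec:pieces}

For the whole of this section, $T$ is $\omega$-categorical. Let $A$ be a finite set and let $a\notin\acl(A)$ be a real tuple. Mutual domination over $A$ is an $A$-invariant equivalence relation on the realizations of $\tp(a/A)$, so it is definable over $A$. We call its classes the \emph{pieces} over $A$. The piece containing $a$ is coded by an imaginary element $e\in\dcl(Aa)$.

There is more than one piece. Indeed, if $a'\equiv_A a$ and $a'\ind_A a$, then $a$ does not dominate $a'$ over $A$, since $a'$ depends on itself by strictness. We now show that the set of pieces has finite rank.

\begin{theorem}\label{thm:piece}
The code $e$ of the piece of $a$ over $A$ satisfies $\U(e/A)\leq\wt(a/A)$.
\end{theorem}

The proof relies on the fact that domination of $a$ forces algebraicity of $e$.

\begin{lemma}\label{lem:acl}
If a set $Y\supseteq A$ dominates $a$ over $A$, then $e\in\acl(Y)$.
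\end{lemma}

\begin{proof}
Choose a basis $(M,\bar b)$ for $a$ over $A$ with $M\ind_A aY$. Every $b_i$ depends on $Y$ over $M$. Otherwise, we would have $Mb_i\ind_A Y$ and hence $Mb_i\ind_A a$, which is false. By Lemma~\ref{lem:dom}(i) and Lemma~\ref{lem:twins}, we can replace the tuples $b_i$ by twins to obtain a basis $(M,\bar b)$ with $\bar b\ind_{MY}a$. Since $a\ind_Y M$, this gives $a\ind_Y M\bar b$.

Choose $a'\equiv_{MY\bar b}a$ with $a'\ind_{MY\bar b}a$. Then $a'\ind_Y M\bar b\,a$. In particular, $M\ind_{Ya}a'$, and together with $M\ind_A aY$ we obtain
\[
M\ind_A aa'.
\]
The pair $(M,\bar b)$ is a basis for both $a$ and $a'$. By Lemma~\ref{lem:basis}, these two tuples dominate each other over $M$.

We claim that they also dominate each other over $A$. Let $X\ind_A a$. Replacing $X$ by a conjugate over $Aaa'$, we may assume $M\ind_A aa'X$. Then $X\ind_M a$, and hence $X\ind_M a'$. As $X\ind_A M$, we get $X\ind_A a'$. The other direction is symmetric.

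Thus $a$ and $a'$ lie in the same piece, so $e\in\dcl(Aa)\cap\dcl(Aa')$. Now $a\ind_Y a'$ implies $e\ind_Y e$, and strictness yields $e\in\acl(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:piece}]
Let $n=\wt(a/A)$. Consider sets $A\subseteq Y_0\subseteq\dots\subseteq Y_m$ such that $e$ depends on $Y_{j+1}$ over $Y_j$ for all $j<m$. Choose a basis $(M,\bar b)$ for $a$ over $A$ with $M\ind_A aY_m$. For $J\subseteq\{1,\dots,n\}$, write $b_J=(b_i)_{i\in J}$, and set
\[
d_j=\max\{|J|\colon b_J\ind_M Y_j\}.
\]
Then $n\geq d_0\geq\dots\geq d_m\geq0$. It suffices to show that this sequence is strictly decreasing.

Suppose that $d_j=d_{j+1}$, and choose $J$ of this size with $b_J\ind_M Y_{j+1}$. Set $Z=MY_jb_J$. Every $b_i$ depends on $Z$ over $M$. For $i\in J$ this follows from strictness, and for $i\notin J$ it follows from $|J|=d_j$. By Lemmas~\ref{lem:dom} and~\ref{lem:basis}, the set $Z$ dominates $a$ over $M$. As $A\subseteq M\subseteq Z$, it also dominates $a$ over $A$. Hence Lemma~\ref{lem:acl} gives $e\in\acl(MY_jb_J)$.

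Since $b_J\ind_{MY_j}Y_{j+1}$, we deduce $e\ind_{MY_j}Y_{j+1}$. The choice of $M$ ensures $e\ind_{Y_j}M$. Therefore $e\ind_{Y_j}Y_{j+1}$, which is a contradiction.
\end{proof}

To prove Theorem~\ref{thm:B}, we divide the pieces into smaller pieces. This process has to stop because there are only finitely many types of pairs.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The lower bound is Lemma~\ref{lem:lower}. For the upper bound, we construct $\emptyset$-definable equivalence relations $E_0\supsetneq E_1\supsetneq\cdots$ on $P$, starting with $E_0=P\times P$. Let $e_i$ be the code of the $E_i$-class of $a$. As $P$ is a complete type, this class is the set of realizations of $\tp(a/e_i)$.

If $a\in\acl(e_i)$, we stop. Otherwise, we divide every $E_i$-class into its pieces over the code of that class. The resulting equivalence relation $E_{i+1}$ is invariant, hence definable, and it is strictly finer than $E_i$. By Theorem~\ref{thm:piece},
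\[
\U(e_{i+1}/e_i)\leq\wt(a/e_i)\leq\beta(a).
\]
Every $E_i$ is a non-empty union of some of the $t$ types of pairs from $P$. So the process stops at an index $r\leq t-1$, and then $a\in\acl(e_r)$. If the action on $P$ is primitive, then $r\leq1$.

Now let $Y_0\subseteq\dots\subseteq Y_m$ be such that $a$ depends on $Y_{j+1}$ over $Y_j$ for all $j<m$. For each $j$, there is an index $i<r$ such that $e_{i+1}$ depends on $Y_{j+1}$ over $Y_je_i$. Otherwise, as $e_0\in\dcl(\emptyset)$ and $e_i\in\dcl(e_{i+1})$, transitivity would give $e_r\ind_{Y_j}Y_{j+1}$ and thus $a\ind_{Y_j}Y_{j+1}$. A fixed index $i$ occurs for at most $\U(e_{i+1}/e_i)$ values of $j$. Hence $m\leq r\beta(a)$, which proves both claims.
\end{proof}

\section{Stable, simple and rosy theories}\label{sec:forking}

It remains to relate bounded weight to burden. An \emph{inp-pattern} of depth $m$ in the variables $x$ consists of formulas $\varphi_i(x,y_i)$, numbers $k_i\in\mathbb N$ and tuples $d_{i,k}$, for $1\leq i\leq m$ and $k\in\mathbb N$, with two properties:
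\begin{itemize}
\item for each $i$, the set $\{\varphi_i(x,d_{i,k})\colon k\in\mathbb N\}$ is $k_i$-inconsistent;
\item for each map $f$, the set $\{\varphi_i(x,d_{i,f(i)})\colon 1\leq i\leq m\}$ is consistent.
\end{itemize}
The theory has \emph{finite burden} if the depth of inp-patterns in a single variable is bounded. By Chernikov's submultiplicativity theorem \cite{Che}, the depth is then bounded for every fixed finite tuple of variables. Finite dp-rank implies finite burden \cite{AdlB,Che}.

The following lemma is due to Adler \cite{AdlB} for simple theories. The corresponding argument for thorn-forking goes back to Onshuus and Usvyatsov \cite{OU}. For completeness, we give a joint proof. Recall that a \emph{Morley sequence} over $C$ is a sequence that is indiscernible and independent over $C$, and that every tuple starts one \cite{Adl}.

\begin{lemma}\label{lem:burden}
Let $T$ have finite burden. If $T$ is simple, then forking has bounded weight. If $T$ is rosy, then thorn-forking has bounded weight.
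\end{lemma}

\begin{proof}
Let $(X_1,\dots,X_m)$ be independent over $D$, and let the real tuple $a$ depend on each $X_i$ over $D$. We first find a set $C$, tuples $d_1,\dots,d_m$ that are independent over $C$, and formulas $\varphi_i(x,y_i)$ over $C$ such that
\begin{enumerate}[(a)]
\item $\varphi_i(a,d_i)$ holds, and
\item for every Morley sequence $(d_{i,k})_k$ over $C$ starting with $d_i$, the set $\{\varphi_i(x,d_{i,k})\colon k\in\mathbb N\}$ is $k_i$-inconsistent for some $k_i$.
\end{enumerate}

In the simple case, let $C=D$ and choose $\varphi_i(x,d_i)\in\tp(a/DX_i)$ forking over $D$. Then (b) is Kim's lemma \cite{Kim}.

In the rosy case, we use the following description from \cite{Adl}. A tuple $a$ is thorn-independent from $X$ over $D$ if and only if, for every algebraically closed $B\supseteq DX$, there is $a'\equiv_{DX}a$ such that $\acl(C'a')\cap B=\acl(C')$ whenever $D\subseteq C'\subseteq B$. For each $i$, let $B_i\supseteq DX_i$ witness the failure of this condition for $X_i$. Every conjugate of $B_i$ over $DX_i$ is also a witness, so we may assume that $(B_1,\dots,B_m)$ is independent over $D$. Taking $a'=a$, we find sets $D\subseteq C_i\subseteq B_i$ and elements
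\[
d_i\in\bigl(\acl(C_ia)\cap B_i\bigr)\setminus\acl(C_i).
\]
Let $C=C_1\cdots C_m$. Then $d_1,\dots,d_m$ are independent over $C$, and $d_i\ind_{C_i}C$ gives $d_i\notin\acl(C)$. Choose a formula $\varphi_i(x,y_i)$ over $C$ that holds for $(a,d_i)$ and has fewer than $k_i$ solutions $y_i$ for every value of $x$, where $k_i\in\mathbb N$. A Morley sequence over $C$ starting with $d_i$ has distinct terms, so (b) holds.

\medskip
In both cases, we now choose for $i=1,\dots,m$ a Morley sequence $I_i=(d_{i,k})_k$ over $CI_1\cdots I_{i-1}d_{i+1}\cdots d_m$ that starts with $d_i$. By induction, the family $(I_1,\dots,I_i,d_{i+1},\dots,d_m)$ is independent over $C$, and $I_i$ is a Morley sequence over $C$. For every map $f$, replacing the entries from the last to the first shows that
\[
(d_{1,f(1)},\dots,d_{m,f(m)})\equiv_C(d_1,\dots,d_m).
\]
Together with (a) and (b), this gives an inp-pattern of depth $m$ in the variables of $a$. Here, the parameters from $C$ are absorbed into the tuples $d_{i,k}$, and imaginary parameters are replaced by real representatives. Hence $m$ is bounded in terms of the length of $a$.
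\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:burden}, Theorem~\ref{thm:B} applies to forking if $T$ is simple, and to thorn-forking if $T$ is rosy. As there are only finitely many $1$-types over $\emptyset$, this proves (ii) and (iii). If $T$ is stable, then it is superstable by (ii). Every superstable $\omega$-categorical theory is $\omega$-stable by Lachlan's theorem \cite{Lac}, so (i) follows.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that bounded weight forces finite rank in $\omega$-categorical theories. The decisive step was the amalgamation of minimally dependent families in Theorem~\ref{thm:twin}. As a consequence, the structure theory of \cite{CHL} and the quasi-finite axiomatizability results of Hrushovski \cite{HruT} apply to all $\omega$-categorical stable structures of finite dp-rank. This includes the stable $\omega$-categorical structures with polynomially many $1$-types over finite sets, because an inp-pattern of depth $m$ produces at least $cn^m$ types over $O(n)$ points for some $c>0$.

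\medskip
None of the hypotheses can be omitted. Hrushovski's example \cite{HruP} is $\omega$-categorical and stable, but not superstable. An infinite descending chain of equivalence relations, in which every class splits into infinitely many classes of the next relation, is stable of dp-rank one and is not superstable. The dense meet-tree is $\omega$-categorical of dp-rank one, but it is not rosy. Moreover, the upper bound in Theorem~\ref{thm:B} is attained by a finite chain of equivalence relations of the above kind, where $\beta(a)=1$ and $\U(a/\emptyset)=t-1$.

\medskip
Two related problems are not settled by our method. The proof of Theorem~\ref{thm:twin} needs a bound on the weight that is uniform in the base. We do not know whether an $\omega$-categorical stable theory is $\omega$-stable as soon as each individual type has finite weight. For the same reason, we do not decide whether every $\omega$-categorical supersimple theory has finite rank. By Theorem~\ref{thm:A}, a counterexample to either statement has infinite burden.

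\end{document}
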